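# A design-wise sharp oracle inequality for the Lasso and a counterexample to the Geometric Lemma

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compare the constrained Lasso with the minimax prediction risk of the design at hand, with no assumption on that design. If there are $p$ covariates and the minimax risk over the $\ell_1$ ball is at most $\sigma^2k$, the Lasso satisfies a sharp oracle inequality with a remainder of order $\sigma^2(k\log(2\ell)+\sqrt{k\ell})$, where $\ell=\log(ep/k)$. This order is attained for all $k$ and $p$. A polynomial-time variant is minimax for every design up to a factor of order $\log\log p$, whereas earlier guarantees lose a power of $\log p$. The extremal designs disprove the Geometric Lemma conjectured by Milman and Szarek, and we determine the order of the factor by which it fails.

## 1. Introduction

Least squares under an $\ell_1$ constraint, the Lasso [20], is a standard tool for high-dimensional prediction and for convex aggregation. Its error is known to be optimal for well-conditioned or least favorable designs [18, 21]. Correlations between covariates, however, can make prediction much easier, and a bound that is optimal for the worst design says little about a given one.

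This paper takes as its benchmark the minimax risk of the given design. Neykov [14] characterized this risk for every convex constraint in terms of local entropy, using an estimator that is not tractable. Least squares can miss the benchmark by a polynomial factor on general convex sets [7, 23]; see [15, 17] for recent comparisons. For $\ell_1$ balls, the closest work is that of Zhang [23], who fits a subspace freely and applies the constraint on its orthogonal complement. His estimator, which has a polynomial-time version, is minimax for every design up to a power of $\log p$.

The underlying question also arises in convex geometry. Let $K$ be the convex hull of at most $e^k$ points, and suppose that $K$ can be covered by $e^k$ translates of the Euclidean unit ball $B$. Milman and Szarek [13] conjectured, under the name *Geometric Lemma*, that the Gaussian width satisfies
$$
w(K\cap B)\le C\sqrt k. \tag{1}
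$$
In their notation, this reads $M^*(K\cap B)\le C\sqrt{k/n}$. They proved (1) up to a power of a logarithm, and their estimate was used in the proof of the duality of Euclidean metric entropy [1]. To our knowledge, the conjecture has remained open.

In the analysis of Slope [5, 3] and of Graph-Slope by Bellec, Salmon and Vaiter [4], the coefficient of rank $j$ is charged the noise level $\sqrt{\log(2p/j)}$ instead of the uniform level $\sqrt{\log p}$. The noise only has to be controlled with probability $1/2$, since strong convexity and Gaussian concentration then give a sharp oracle inequality. We use this last step in Theorem 2.1, where a rank-dependent count of averages of covariates also refines $\log p$ to $\log(ep/k)$. In the counterexample, the thresholds at the successive depths of a forest resemble the Slope weights. We obtain three results.

1. We determine, up to constants, the largest possible risk of the Lasso in terms of $p$ and of the minimax risk (Corollary 2.2 and Theorem 3.4).
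2. We give a polynomial-time estimator that is minimax for every design up to a factor of order $\log\log p$ (Theorem 3.1).
3. We show that (1) is false, and that the correct bound is of order $\sqrt k\log k$ (Corollary 2.3 and Theorem 3.3).

The iterated logarithm counts scales. Once a subspace is removed, about $\log\log(p/k)$ doublings separate the averages of covariates that can be enumerated from those that are concentrated. At each doubling, least squares can overfit by the whole minimax risk. In our example, rank-dependent thresholds pay this price only once.

### 1.1. Model and notation

Let $X\in\mathbb R^{n\times p}$ have columns $X_1,\dots,X_p$. Absorbing the $\ell_1$ radius into $X$, we set
$$
K=\{Xb:\|b\|_1\le1\}.
$$
We observe $y=\theta^\star+\varepsilon$, where $\varepsilon\sim\mathcal N(0,\sigma^2I_n)$. The minimax risk of a set $A$ is
$$
\mathcal M(A)=\inf_{\hat\theta}\sup_{\theta^\star\in A}\mathbb E\|\hat\theta-\theta^\star\|^2 .
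$$
Note that $\mathcal M(K)\le\sigma^2p$.

The letters $c,C$ denote positive absolute constants that may change from line to line, and $[p]=\{1,\dots,p\}$. The vector $\xi$ is standard Gaussian, $w(A)=\mathbb E\sup_{x\in A}\langle\xi,x\rangle$, and $P_E$ is the orthogonal projection onto a subspace $E$. For a random vector $Z$, we write $\operatorname{sd}(Z)=(\mathbb E\|Z-\mathbb EZ\|^2)^{1/2}$. A set is *$\rho$-separated* if its pairwise distances exceed $\rho$.

Let $H(A,\rho)$ be the logarithm of the least number of closed balls of radius $\rho$ that cover $A$. We use the following standard facts.

- A maximal $\rho$-separated subset of $A$ has log-cardinality between $H(A,\rho)$ and $H(A,\rho/2)$. In particular, $A$ contains a $2\rho$-net with at most $e^{H(A,\rho)}$ points.
- A symmetric convex set $A$ is covered by $e^{H(A,\rho)}$ translates of $2(A\cap\rho B)$.
- For a finite set $U$ of unit vectors, $\mathbb E\max_{u\in U}\langle\xi,u\rangle^2\le C\log(2|U|)$.
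- For bounded convex $A$ and any $\rho>0$, the two-point method and least squares over a net give
$$
c\min\{\sigma^2,\operatorname{diam}(A)^2\}\le\mathcal M(A)\le C\big(\rho^2+\sigma^2H(A,\rho)\big). \tag{2}
$$

### 1.2. The estimators

For a subspace $E\subset\mathbb R^n$ and a nonempty set $S\subset[p]$, define
$$
K_{E,S}=E+\operatorname{conv}\{\pm X_j:j\in S\},\qquad
\hat\theta_{E,S}=\operatorname*{argmin}_{\theta\in K_{E,S}}\|y-\theta\|^2 .
$$
The choice $E=\{0\}$, $S=[p]$ gives the fitted values $\hat\theta^{\rm L}$ of the constrained Lasso. The choice $S=[p]$ with a general $E$ gives the estimators of [23]. The option of discarding columns is used only in Section 3.1.

## 2. Theoretical guarantees: sharp oracle inequality

For $k\in[p]$, we write
$$
\ell=\log(ep/k),\qquad t=\min(k,\ell).
$$

**Theorem 2.1.** *Let $k\in[p]$ satisfy $\mathcal M(K)\le\sigma^2k$, and define*
$$
\Delta=\dim E+k\log(2t)+\sqrt{k\min\{\ell,\log(2|S|)\}} .
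$$
*For any $\theta^\star\in\mathbb R^n$ and $\delta\in(0,1)$, with probability at least $1-\delta$,*
$$
\|\hat\theta_{E,S}-\theta^\star\|^2\le\min_{\theta\in K_{E,S}}\|\theta-\theta^\star\|^2+\sigma^2\Big(C\sqrt\Delta+\sqrt{2\log(1/\delta)}\Big)^2. \tag{3}
$$
*The same bound holds in expectation with remainder $C\sigma^2\Delta$.*

*Proof.* By scaling, assume that $\sigma=1$. Define
$$
f(z)=\sup_{v\in2K_{E,S}}\big(2\langle z,v\rangle-\|v\|^2\big)=\|z\|^2-\operatorname{dist}(z,2K_{E,S})^2 .
$$
Write $\hat\theta=\hat\theta_{E,S}$. For $\theta\in K_{E,S}$, the inequality $\langle y-\hat\theta,\theta-\hat\theta\rangle\le0$ gives
$$
\|\hat\theta-\theta^\star\|^2-\|\theta-\theta^\star\|^2\le2\langle\varepsilon,\hat\theta-\theta\rangle-\|\hat\theta-\theta\|^2\le f(\varepsilon).
$$

Let $\Pi$ be the projection onto $2K_{E,S}$. Then $\nabla f=2\Pi$, and $f(z)\ge\|\Pi z\|^2$ because $0\in K_{E,S}$. Hence $\sqrt f$ is $1$-Lipschitz. By Gaussian concentration [6, Theorem 10.17], $\sqrt{f(\varepsilon)}$ exceeds its median by more than $\sqrt{2\log(1/\delta)}$ with probability at most $\delta$. The median is at most $\sqrt{2\mathbb Ef(\xi)}$. Both claims therefore follow from
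$$
\mathbb Ef(\xi)\le C\Delta, \tag{4}
$$
which we now prove. Set $r=48\sqrt k$.

*Step 1: the critical rank.* Let $m=\lceil k/\ell\rceil$, so that $m\le p$ and $k/m\le t$. An *$m$-average* is an average of $m$ signed columns, with repetitions allowed. The logarithm of the number of $m$-averages is at most
$$
\log\binom{2p+m-1}{m}\le m\log\frac{3ep}{m}\le m\big(\ell+\log(3\ell)\big)\le3(k+\ell). \tag{5}
$$
The quantity $m\log(3ep/m)$ has the order of $\sum_{j\le m}\log(2p/j)$. Thus $m$ is, up to a constant, the rank at which the squared Slope weights add up to $k$.

By Lemma A.2, there is a subspace $F_0\supset E$, of dimension at most $\dim E+2k$, that is within distance $4\pi k$ of every column. Any $u\in K$ is the mean of a random signed column. Following Maurey, let $Z$ be the average of $m$ independent copies of this column. For every subspace $F\supset F_0$,
$$
\mathbb EZ=u,\qquad \operatorname{sd}(P_{F^\perp}Z)\le4\pi k/\sqrt m\le\sqrt t\,r. \tag{6}
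$$

*Step 2: removal of a subspace.* We claim that $H(P_{F_0^\perp}K,\sqrt t\,r)\le6k$. If $k\ge\ell$, this follows from (5) and (6). If $k<\ell$, then $t=k$ and $P_{F_0^\perp}K\subset4\pi kB\subset\sqrt t\,rB$.

Lemma A.5 with $R=16\sqrt t$ now provides $F\supset F_0$ such that, with $P=P_{F^\perp}$,
$$
\dim F\le\dim E+Ck\log(2t),\qquad H(PK,r)\le Ck. \tag{7}
$$

*Step 3: control of the noise.* Let $\mathcal N\subset PK$ be a $2r$-net with $\log|\mathcal N|\le Ck$. Let $G$ be the function given by Lemma A.3 for this net and $\eta=2r$, so that $\mathbb EG(\xi)^2\le Ck$.

For each $m$-average $x$ of columns indexed by $S$, fix a decomposition
$$
Px=q(x)+e(x),\qquad q(x)\in\mathcal N,\quad\|e(x)\|\le2r.
$$
Set $G'(z)=\max_x|\langle z,e(x)\rangle|/(2r)$. If $k\ge\ell$, there are at most $e^{6k}$ such averages. If $k<\ell$, then $m=1$, there are at most $2|S|$ of them, and $\log(2|S|)\le\ell+\log k\le2\ell$. In both cases,
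$$
\mathbb EG'(\xi)\le C\sqrt{k+\min\{\ell,\log(2|S|)\}}.
$$

Let $v\in K_{E,S}$. Since $E\subset F$, we have $Pv=\mathbb E[PZ]$ for a random $m$-average $Z$ that uses only columns indexed by $S$ and satisfies $\operatorname{sd}(PZ)\le\sqrt t\,r$. Therefore
$$
\|\mathbb Eq(Z)\|\le\|v\|+2r,\qquad\operatorname{sd}(q(Z))\le(\sqrt t+2)r.
$$
Decompose $v=P_Fv+\mathbb Eq(Z)+\mathbb Ee(Z)$ and apply Lemma A.3 to $q(Z)$. For all $z$, we obtain $\langle z,v\rangle\le a(z)\|v\|+b(z)$, where
$$
a(z)=\|P_Fz\|+G(z),\qquad b(z)=Cr\log(2t)\,G(z)+2rG'(z).
$$
It follows that $f\le a^2+4b$. By (7), $\mathbb Ea(\xi)^2\le C(\dim E+k\log(2t))$. The bounds on $G$ and $G'$ give $\mathbb Eb(\xi)\le C\Delta$. This proves (4). ∎

The passage from a localized supremum to a sharp oracle inequality follows [2, 4]. The new part is (4), which bounds this supremum in terms of the minimax risk. No compatibility factor or normalization of the columns is involved.

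**Corollary 2.2.** *If $k\in[p]$ and $\mathcal M(K)\le\sigma^2k$, the Lasso satisfies (3) with $\Delta$ replaced by*
$$
\Delta^{\rm L}(k,p)=k\log(2\ell)+\sqrt{k\ell}.
$$
*In particular, if $\mathcal M(K)\ge\sigma^2\log(ep)$, then*
$$
\sup_{\theta^\star\in K}\mathbb E\|\hat\theta^{\rm L}-\theta^\star\|^2\le C\,\mathcal M(K)\log\log(16p).
$$

*Proof.* Take $E=\{0\}$ and $S=[p]$ in Theorem 2.1. For the second claim, take $k=\lceil\mathcal M(K)/\sigma^2\rceil$, so that $\ell\le k$. ∎

We turn to the Geometric Lemma. Let $\gamma(k)$ be the supremum of $w(A\cap B)/\sqrt k$, over all dimensions and all symmetric polytopes $A$ with at most $e^k$ vertices and $H(A,1)\le k$. Conjecture (1) would make $\gamma$ bounded.

**Corollary 2.3.** *For all $k\ge2$, we have $\gamma(k)\le C\log k$.*

*Proof.* Let $K=\sqrt kA$, with its $p\le e^k$ vertices as columns, and let $\sigma=1$. By (2), $\mathcal M(K)\le k_1$ for some integer $k_1$ with $k\le k_1\le Ck$.

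If $p<k_1$, then $w(A\cap B)\le\sqrt p\le C\sqrt k$. Otherwise, (4) with $E=\{0\}$ and $S=[p]$ gives $\mathbb Ef(\xi)\le Ck\log k$. Every $v\in K\cap\sqrt kB$ satisfies $2\langle\xi,v\rangle\le f(\xi)+k$, so $\sqrt k\,w(A\cap B)\le Ck\log k$. ∎

## 3. Algorithm and examples

### 3.1. Algorithm

The term $\sqrt{k\ell}$ in Corollary 2.2 comes from columns that are numerous but statistically indistinguishable. It disappears when such columns are merged. Assume that $\sigma$ is known, and rescale so that $\sigma=1$.

**Algorithm 1.**

1. If $\max_j\|X_j\|\le1$, return $0$.
2. For each $j\in[p]$, let $E_j$ be the range of $X$ if $\operatorname{rank}X\le2j$. Otherwise, let $E_j$ be spanned by $2j$ independent columns whose volume cannot be more than doubled by exchanging one column.
3. For each $j\in[p]$, select greedily a maximal set $S_j$ of columns whose projections onto $E_j^\perp$ are $96\sqrt j$-separated.
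4. Let $\hat\jmath$ minimize $j+\log|S_j|/\log(2j)$, and return $\tilde\theta=\hat\theta_{E_{\hat\jmath},S_{\hat\jmath}}$.

Greedy selection of $d$ columns achieves the maximal volume up to a factor $d!$ [9]. Starting from this selection, step 2 needs at most $\log_2((2j)!)$ exchanges. The algorithm thus consists of polynomially many arithmetic operations and one convex quadratic program.

**Theorem 3.1.** *For every nonzero design, with $k=\lceil\mathcal M(K)/\sigma^2\rceil$,*
$$
\sup_{\theta^\star\in K}\mathbb E\|\tilde\theta-\theta^\star\|^2\le C\,\mathcal M(K)\log(2t)\le C\,\mathcal M(K)\log\log(16p).
$$

*Proof.* If the algorithm stops at step 1, the claim follows from (2). Otherwise (2) gives $\mathcal M(K)\ge c$, so $k\le C\mathcal M(K)$.

Let $r=48\sqrt k$. By Lemma A.2, $P_{E_k^\perp}K\subset\sqrt k\,rB$. Lemma A.1 then gives
$$
\log|S_k|\le H(P_{E_k^\perp}K,r)\le Ck\log(2k).
$$
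By the choice of $\hat\jmath$, we have $\hat\jmath\le Ck$ and $\log|S_{\hat\jmath}|\le Ck\log(2k)$.

By maximality of $S_{\hat\jmath}$, every column lies within $96\sqrt{\hat\jmath}$ of $K_{E_{\hat\jmath},S_{\hat\jmath}}$. By convexity and symmetry, so does every $\theta^\star\in K$. Theorem 2.1 therefore bounds the risk by
$$
C\Big(k\log(2t)+\sqrt{k\min\{\ell,k\log(2k)\}}\Big).
$$
The square root is at most $k$ if $k\ge\ell$, and at most $k\sqrt{\log(2t)}$ otherwise. ∎

**Remark.** We do not know whether a constant factor can be achieved in polynomial time for every design. Theorem 3.4 below shows that the Lasso does not achieve it.

### 3.2. Example on a forest

Throughout this subsection, $\sigma=1$. The construction is a weighted version of the flows on trees studied in [8, 22]. Cancellations along branches similar to the one used below appear in the work of Lifshits [12] on critical summation operators.

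Fix integers $k,J\ge1$. Consider a forest with $k$ roots, placed at depth $0$, in which each vertex of depth $i-1$ has $2^{2^i}$ children, for $i\in[J]$. The number $n_i$ of vertices of depth $i$ is at most $k4^{2^i}$.

Coordinates are indexed by the vertices $v$ of positive depth $i(v)$. There is one column for each leaf. It equals $k2^{-i(v)/2}$ at each vertex $v$ on the path to that leaf, and it vanishes elsewhere. Let $K_{k,J}$ be the symmetric convex hull of these columns.

Define the weights $\lambda_v=2\cdot2^{i(v)/2}$. Up to a constant, $\lambda_v$ equals $\sqrt{\log(2n_{i(v)}/k)}$, the Slope weight of rank $k$ among the coordinates of the same depth. We have
$$
\sum_ve^{-\lambda_v^2/2}\le k\sum_{i\ge1}(4/e^2)^{2^i}\le k/2. \tag{8}
$$

**Proposition 3.2.** *The following hold.*

1. *Soft thresholding at the levels $\lambda_v$ has risk at most $21k$ on $K_{k,J}$.*
2. *$H(K_{k,J},2\sqrt k)\le10k$.*
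3. *There is $\bar x=\bar x(\xi)\in K_{k,J}$ with $\|\bar x\|^2\le k$ and $\mathbb E\langle\xi,\bar x\rangle\ge c\,kJ$.*
4. *There is $\zeta=\zeta(\xi)$ with $\mathbb E\zeta^2\le k$ such that $\langle\xi,x\rangle\le2kJ+\zeta\|x\|$ for all $x\in K_{k,J}$.*

*Proof.* Let $x=Xb$ with $\|b\|_1\le1$. Let $\mu(v)$ be the sum of $|b_u|$ over the leaves $u$ whose path contains $v$, and set $s_v=k2^{-i(v)}\mu(v)$. Then
$$
|x_v|\le2^{i(v)/2}s_v,\qquad\sum_{v:\,i(v)=i}s_v\le k2^{-i}. \tag{9}
$$
Along any path from a root, $s_v$ is at least halved at each step. The sum of $\min(s_v,1/s_v)$ along the path is therefore at most $4$. Consequently,
$$
\sum_v\min(x_v^2,2^{i(v)})\le k\sum_v\mu(v)\min(s_v,1/s_v)
=k\sum_u|b_u|\sum_{v\text{ on the path to }u}\min(s_v,1/s_v)\le4k, \tag{10}
$$
where the terms with $\mu(v)=0$ are zero.

*Claim 1.* Soft thresholding at level $\lambda$ has risk at most $e^{-\lambda^2/2}+\min(x^2,1+\lambda^2)$ at a scalar $x$ [11]. Sum this over $v$ and use (8) and (10).

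*Claim 2.* Let $z_v\in\mathbb Z$ be $x_v2^{-i(v)/2}$ rounded toward zero. By (10), the vector $(2^{i(v)/2}z_v)_v$ is within $2\sqrt k$ of $x$. Define
$$
L(z)=\sum_{v:\,z_v\ne0}\big(\lambda_v^2/2+|z_v|\big).
$$
If $z_v\neq0$, then $\lambda_v^2/2=2\min(x_v^2,2^{i(v)})$. Hence (9) and (10) give $L(z)\le8k+k$. On the other hand, summing over all integer vectors and using (8),
$$
\sum_ze^{-L(z)}\le\prod_v\big(1+2e^{-\lambda_v^2/2}\big)\le e^k.
$$
At most $e^{10k}$ vectors therefore satisfy $L(z)\le9k$.

*Claim 3.* Starting from each root, move repeatedly to the child with the largest value of $\xi$. Let $\bar x$ be the average of the $k$ columns so obtained. Their supports are disjoint, so $\|\bar x\|^2=k\sum_{i\le J}2^{-i}\le k$. The value selected at depth $i$ is a maximum of $2^{2^i}$ independent standard Gaussian variables, and has mean at least $c2^{i/2}$. Each depth thus contributes at least $ck$ to $\mathbb E\langle\xi,\bar x\rangle$.

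*Claim 4.* Let $\zeta^2=\sum_v(|\xi_v|-\lambda_v)_+^2$. By (8), $\mathbb E\zeta^2\le k/2$. Moreover, $\langle\xi,x\rangle\le\sum_v\lambda_v|x_v|+\zeta\|x\|$, and the sum is at most $2kJ$ by (9). ∎

Inequality (10) explains the example. The sequence $s_v$ crosses the level $1$ at most once along a path, so the cost of describing $x$ does not grow with $J$. The correlation with the noise accumulates over all $J$ depths.

**Theorem 3.3.** *The Geometric Lemma is false. More precisely, $c\log k\le\gamma(k)\le C\log k$ for all $k\ge2$.*

*Proof.* The upper bound is Corollary 2.3. For $k<20$, a unit segment gives the lower bound.

For $k\ge20$, let $k'=\lfloor k/10\rfloor$, $J=\lfloor\log_2k'\rfloor$ and $A=K_{k',J}/(2\sqrt{k'})$. This polytope has at most $2k'4^{k'}\le e^k$ vertices. Claim 2 of Proposition 3.2 gives $H(A,1)\le k$, and claim 3 gives $w(A\cap B)\ge c\sqrt{k'}J$. ∎

The same example shows that Corollary 2.2 cannot be improved. We add one long column, along which least squares is drawn by the noise. This device goes back to the counterexamples in [7, 23].

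**Theorem 3.4.** *For all integers $1\le k\le p$, there is a design with $p$ columns such that $\mathcal M(K)\le Ck$ and*
$$
\sup_{\theta^\star\in K}\mathbb E\|\hat\theta^{\rm L}-\theta^\star\|^2\ge c\,\Delta^{\rm L}(k,p).
$$

*Proof.* Suppose that a symmetric polytope $K_0$ and a number $W\ge6k$ have the following two properties.

- Some $\bar x(\xi)\in K_0$ satisfies $\|\bar x\|^2\le k$ and $\mathbb E\langle\xi,\bar x\rangle\ge W$.
- For all $x\in K_0$, $\langle\xi,x\rangle\le C_1W+\zeta\|x\|$, where $\mathbb E\zeta^2\le k$.

Add a coordinate $e_0$ and the column $\theta^\star=\sqrt{W/2}\,e_0$. The resulting polytope $K$ lies in $\mathbb Re_0\times K_0$, so $\mathcal M(K)\le\mathcal M(K_0)+1$.

With noise $\xi$, the Lasso maximizes
$$
\Gamma(\theta)=\langle\xi,\theta-\theta^\star\rangle-\tfrac12\|\theta-\theta^\star\|^2
$$
over $K$. Comparison with $\bar x$ gives $\mathbb E\Gamma(\hat\theta^{\rm L})\ge3W/4-k/2$. Write $\hat\theta^{\rm L}=(1-\alpha)\theta^\star+x$, where $\alpha\in[0,2]$ and $x\in\alpha K_0$. The second property gives
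$$
\Gamma(\hat\theta^{\rm L})\le\xi_0^2/2+\zeta^2/2+\alpha C_1W.
$$
Hence $C_1W\,\mathbb E\alpha\ge3W/4-3k/2\ge W/2$, and
$$
\mathbb E\|\hat\theta^{\rm L}-\theta^\star\|^2\ge(W/2)\,\mathbb E\alpha^2\ge W/(8C_1^2). \tag{11}
$$

Fix a large absolute constant $C_0$. We distinguish three cases, and pad the design with zero columns when needed.

*Case $\Delta^{\rm L}\le C_0k$.* Take $X_j=ke_j$ for $j\le k$. Then $[-1,1]^k\subset K\subset\mathbb R^k$, so $ck\le\mathcal M(K)\le k$. The maximal risk of the Lasso is at least $\mathcal M(K)$.

*Case $\Delta^{\rm L}>C_0k$ and $k\log(2\ell)\ge\sqrt{k\ell}$.* Let $J$ be the largest integer with $k4^{2^J}\le p-1$. For $C_0$ large, $J\ge c\log(2\ell)$. By Proposition 3.2, we have $\mathcal M(K_{k,J})\le21k$, and (11) applies to $K_0=K_{k,J}$ with $W=ckJ\ge6k$.

*Remaining case.* Let $K_0$ be the $\ell_1$ ball of radius $\sqrt k$ in $\mathbb R^{p-1}$, so that $\mathcal M(K_0)\le k$. Take for $\bar x$ the vertex most correlated with $\xi$, and set $\zeta^2=\sum_j(|\xi_j|-\sqrt{2\log p})_+^2$. Then (11) applies with $W=c\sqrt{k\log p}$. For $C_0$ large, this is at least $6k$ and at least a constant times $\sqrt{k\ell}$. ∎

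## Appendix A. Preliminary lemmas

In this appendix, $\sigma=1$. In Lemmas A.1, A.2 and A.5, we assume that $k\ge1$ is an integer with $\mathcal M(K)\le k$, and we set $r=48\sqrt k$.

**Lemma A.1.** *For every orthogonal projection $P$ and every $R\ge1$,*
$$
H(PK,r)\le H(PK,Rr)+Ck\log(2R).
$$

*Proof.* Let $\rho_0=r/8$. If $K\cap2\rho_0B$ contains $M\ge2$ points that are $(\rho_0/2)$-separated, Fano's inequality gives
$$
k\ge\frac{\rho_0^2}{16}\Big(1-\frac{2\rho_0^2+\log2}{\log M}\Big).
$$
Since $\rho_0^2=36k$, this forces $\log M\le Ck$.

For $\rho\ge\rho_0$, convexity gives $K\cap2\rho B\subset(\rho/\rho_0)(K\cap2\rho_0B)$, so $H(K\cap2\rho B,\rho/2)\le Ck$. Covering $K$ by translates of $2(K\cap2\rho B)$, we obtain
$$
H(K,\rho)\le H(K,2\rho)+Ck\qquad\text{for all }\rho\ge r/8. \tag{12}
$$

We pass to projections by Ruzsa's covering argument [19]. Let $Q=K/(2R)+(r/2)B$. Choose a maximal set $\Lambda\subset K$ whose nonzero differences lie outside $Q$. Then $K\subset\Lambda+Q$.

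Let $T\subset K$ be a maximal $2Rr$-separated set. The points $x+u/(4R)$, for $(x,u)\in\Lambda\times T$, belong to $2K$ and are $(r/2)$-separated. This follows from the definition of $\Lambda$ when the first components differ, and from that of $T$ otherwise. By (12),
$$
\log|\Lambda|\le H(K,r/8)-H(K,2Rr)\le Ck\log(2R).
$$
The inclusion $PK\subset P\Lambda+PK/(2R)+(r/2)B$ completes the proof. ∎

The next lemma is a variant of the width estimate in [23].

**Lemma A.2.** *The subspace $E_k$ of step 2 of Algorithm 1 has dimension at most $2k$ and is within distance $4\pi k$ of every column.*

*Proof.* Let $d=2k$. The claim is trivial if $\operatorname{rank}X\le d$. Otherwise, let $V$ be the matrix of the $d$ selected columns. Let $\rho_i$ be the distance from the $i$-th of them to the span of the others, and let $\rho=\min_i\rho_i$. The exchange condition implies $\operatorname{dist}(X_j,E_k)\le2\rho$ for all $j$. Moreover,
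$$
\operatorname{tr}(V^\top V)^{-1}=\sum_i\rho_i^{-2}\le d/\rho^2.
$$

Let $b$ have independent coordinates with density $d\cos^2(\pi du/2)$ on $[-1/d,1/d]$. Then $Vb\in K$, and this prior has Fisher information matrix $\pi^2d^2I$. The van Trees inequality [10] states that every estimator satisfies
$$
\mathbb E(\hat b-b)(\hat b-b)^\top\succeq(V^\top V+\pi^2d^2I)^{-1}.
$$
Denoting by $s_i$ the singular values of $V$ and applying Jensen's inequality, we get
$$
k\ge\mathcal M(K)\ge\sum_{i=1}^d\frac1{1+\pi^2d^2s_i^{-2}}\ge\frac d{1+\pi^2d^2/\rho^2}.
$$
Thus $\rho\le\pi d=2\pi k$. ∎

The following lemma alternates Maurey's averaging with rounding to a net, in the spirit of [13].

**Lemma A.3.** *Let $\mathcal N$ be a finite set such that the midpoint of any two of its points is within distance $\eta$ of $\mathcal N$. There is an even continuous function $G\ge0$, with $\mathbb EG(\xi)^2\le C\log(2|\mathcal N|)$, that has the following property. If $Z$ takes values in $\mathcal N$, $\mathbb EZ=x$, and $\operatorname{sd}(Z)\le R\eta$ with $R\ge1$, then*
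$$
\langle z,x\rangle\le G(z)\big(\|x\|+C\eta\log(2R)\big)\qquad\text{for all }z.
$$

*Proof.* For $u,u'\in\mathcal N$, choose $q(u,u')\in\mathcal N$ within $\eta$ of $(u+u')/2$. Let $U$ consist of the normalized nonzero vectors among the points of $\mathcal N$ and the errors $q(u,u')-(u+u')/2$. Then $|U|\le2|\mathcal N|^2$. Set $G(z)=\max_{u\in U}|\langle z,u\rangle|$, with $G=0$ if $U$ is empty.

Define $Z_0=Z$ and $Z_{j+1}=q(Z_j,Z_j')$, where $Z_j'$ is an independent copy of $Z_j$. With $x_j=\mathbb EZ_j$, we have
$$
\|x_{j+1}-x_j\|\le\eta,\qquad|\langle z,x_{j+1}-x_j\rangle|\le\eta G(z),\qquad\operatorname{sd}(Z_{j+1})\le\frac{\operatorname{sd}(Z_j)}{\sqrt2}+\eta.
$$
For $J=\lceil2\log_2R\rceil$, the last inequality gives $\operatorname{sd}(Z_J)\le5\eta$. Since $Z_J\in\mathcal N$,
$$
\langle z,x_J\rangle\le G(z)\,\mathbb E\|Z_J\|\le G(z)\big(\|x\|+J\eta+5\eta\big).
$$
Adding $\langle z,x-x_J\rangle\le J\eta G(z)$ proves the claim. ∎

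We next convert this estimate into a subspace. The smoothing argument is borrowed from Pisier's treatment of $K$-convexity [16].

**Lemma A.4.** *Let $A\subset RB$ be compact, convex and symmetric, with $R\ge16$ and $H(A,1)\le h$, where $h\ge1$. There is a subspace $F$ such that*
$$
\dim F\le Ch,\qquad H(P_{F^\perp}A,\sqrt R)\le ChR^{-1/4}.
$$

*Proof.* Let $\mathcal N\subset A$ be a symmetric $2$-net with at most $2e^h$ points. Set $A'=\operatorname{conv}\mathcal N$ and $s(z)=\max_{x\in A'}\langle z,x\rangle$. By the minimax theorem and Lemma A.3,
$$
\min_{\|u\|\le G(z)}s(z-u)=\max_{x\in A'}\big(\langle z,x\rangle-G(z)\|x\|\big)\le CG(z)\log R.
$$
Let $\varphi(z)$ be the vector $u$ of least norm satisfying $s(z-u)\le CG(z)\log R$. The map $\varphi$ is Borel and odd, and $\mathbb E\|\varphi(\xi)\|^2\le Ch$. Write $Tz$ for its Hermite component of degree one, so that $\|T\|_{\rm HS}^2\le Ch$.

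The operator $Q_\tau g(z)=\mathbb Eg(\tau z+\sqrt{1-\tau^2}\,\xi)$ multiplies the Hermite component of degree $j$ by $\tau^j$. Since $\varphi$ is odd,
$$
\tau(I-T)z=Q_\tau(\mathrm{id}-\varphi)(z)+\psi(z),\qquad\mathbb E\|\psi(\xi)\|^2\le C\tau^6h.
$$
The function $s$ is sublinear and bounded by $R\|\cdot\|$. Jensen's inequality and the choice $\tau=R^{-1/3}$ give
$$
\mathbb Es((I-T)\xi)\le C\sqrt h\big(\tau^{-1}\log R+\tau^2R\big)\le C\sqrt h\,R^{1/3}\log R. \tag{13}
$$

Let $M=I-T^\top$. The left side of (13) equals $w(MA')$. Let $F$ be spanned by the right singular vectors of $M$ with singular value less than $1/2$. On $F$ we have $\|T^\top x\|\ge\|x\|/2$, so $\dim F\le4\|T\|_{\rm HS}^2\le Ch$. For all $x$, we have $\|P_{F^\perp}x\|\le2\|Mx\|$.

Sudakov's inequality [16] states that a $\rho$-separated subset of a set $D$ has log-cardinality at most $Cw(D)^2/\rho^2$. Applied to $MA'$, it gives
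$$
H(P_{F^\perp}A',\sqrt R/2)\le ChR^{-1/3}\log^2R\le ChR^{-1/4}.
$$
Finally, $A\subset A'+2B$ and $\sqrt R/2+2\le\sqrt R$. ∎

**Lemma A.5.** *Let $R\ge16$, and let $F_0$ be a subspace with $H(P_{F_0^\perp}K,Rr)\le6k$. There is a subspace $F\supset F_0$ such that*
$$
\dim F\le\dim F_0+Ck\log R,\qquad H(P_{F^\perp}K,r)\le Ck.
$$

*Proof.* Set $R_0=R$, and $R_{i+1}=2\sqrt{R_i}$ as long as $R_i>16$. Since $R_i/4=(R/4)^{2^{-i}}$, the sequence stops, and
$$
\sum_i\log R_i\le C\log R,\qquad\sum_iR_i^{-1/4}\log R_i\le C. \tag{14}
$$

We construct increasing subspaces $F_i$ such that $A_i=P_{F_i^\perp}K/r$ satisfies $H(A_i,R_i)\le b_i$, starting from $b_0=6k$. By Lemma A.1,
$$
H(A_i,1)\le h_i:=b_i+Ck\log R_i.
$$
Apply Lemma A.4 to $A_i\cap R_iB$ within $F_i^\perp$, and add the resulting subspace to $F_i$ to form $F_{i+1}$. The dimension increases by at most $Ch_i$. The set $A_i$ is covered by $e^{b_i}$ translates of $2(A_i\cap R_iB)$, so we may take
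$$
b_{i+1}=b_i+Ch_iR_i^{-1/4}.
$$

By (14), $b_i\le Ck$ for all $i$, and $\sum_ih_i\le Ck\log R$. Let $F$ be the last subspace of the sequence. Then $H(P_{F^\perp}K,16r)\le Ck$, and a final application of Lemma A.1 gives the claim. ∎
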